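\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Exa}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{MainThm}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gr}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cinfty}{\mathscr{C}^\infty}
\DeclareMathOperator{\ad}{ad}
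\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Hom}{Hom}

\title[]{Stability of homogeneous flows on compact quotients of Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the generator of an ergodic homogeneous flow on a compact quotient $G/\Gamma$ has closed range on smooth functions, for three classes of flows: Kolmogorov flows, flows that are diagonalizable over $\R$, and flows with real spectrum (for instance unipotent ones) lying in a Levi subgroup. The Lie group $G$ is arbitrary and no spectral gap is assumed. The answer is a single Diophantine condition on the real characters of $G$. For these flows it proves Katok's stability conjecture when $[G,G]\Gamma$ is closed, and identifies the exceptions otherwise.
\end{abstract}

\maketitle

\section*{Introduction}

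A smooth flow on a compact manifold $M$, with generator $X$, is called \emph{stable} when $X\cinfty(M)$ is closed in $\cinfty(M)$. Equivalently, invariant distributions are the only obstructions to solving $Xu=f$ in smooth functions. The cohomological equation is well understood for Anosov systems~\cite{lmm}, for ergodic toral automorphisms~\cite{veech} and for accessible partially hyperbolic systems~\cite{kk,wilkinson}; see~\cite{dolgopyat05} for compact group extensions. Flaminio and Forni proved the stability of horocycle flows~\cite{ff03} and of Diophantine nilflows~\cite{ff07}. Unipotent and partially hyperbolic flows of semisimple groups were studied by Wang~\cite{wang12,wang17}.

The basic unstable examples are the Liouville linear flows on tori. Katok conjectured that every unstable homogeneous flow on a compact homogeneous space projects onto one of them~\cite[Conjecture~7.1]{ffrh}. The results above rest on accessibility, on Fourier series, or on explicit models of unitary representations, often combined with a spectral gap. None of these tools is available for a general Lie group, in which compact factors and a radical may both be present.

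Here we study stability with no restriction on the group. Let $G$ be a connected and simply connected Lie group with Lie algebra $\g$, and let $\Gamma\subset G$ be a discrete cocompact subgroup, generated by a finite set $\Sigma$. Each $X\in\g$ generates the flow $x\mapsto\exp(tX)x$ on $M=G/\Gamma$. By a \emph{character} we mean a continuous homomorphism $\xi:G\to\R$, which we identify with its differential in $\g^*$. Our main result implies the following.

\begin{MainThm}\label{thm:intro}
Suppose that $X\in\g$ generates an ergodic flow on $G/\Gamma$, and that one of the following holds:
\begin{enumerate}
\item[(a)] the flow has the Kolmogorov property;
\item[(b)] $\ad X$ is diagonalizable over $\R$;
\item[(c)] $X$ belongs to a semisimple subalgebra of $\g$, and the eigenvalues of $\ad X$ are real.
\end{enumerate}
Then the flow is stable if and only if there exist $c,\tau>0$ such that
\begin{align}\label{eq:intro}
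|\xi(X)|+\max_{\gamma\in\Sigma}\dist(\xi(\gamma),\Z)\geq c|\xi|^{-\tau}\quad\text{for every character $\xi$ with $|\xi|\geq1$.}
\end{align}
\end{MainThm}

If $G$ is perfect then \eqref{eq:intro} is vacuous, so all these flows are stable. This includes every ergodic unipotent flow on a compact quotient of a semisimple group, compact factors being allowed. More generally, when $[G,G]\Gamma$ is closed, \eqref{eq:intro} is the usual Diophantine condition on the maximal toral factor, as Katok predicted (Corollary~\ref{cor:katok}). When $[G,G]\Gamma$ is not closed, the lattice itself can create small divisors (Example~\ref{exa:flat}).

The proof separates algebra from arithmetic. In Section~\ref{sec:algebra} we show that $Xv$ bounds the derivatives of $v$ along a whole ideal of $\g$. These inequalities are linear versions of the Mautner phenomenon~\cite{moore}. They hold in every unitary representation and use only commutation relations. In Section~\ref{sec:ideals} we decide when an ideal, regarded as a system of vector fields, is globally hypoelliptic on $M$ (Theorem~\ref{thm:ideals}). Reducing the regularity of one operator to the global hypoellipticity of a system of invariant vector fields is a technique used for sums of squares in~\cite{afr}, where the toral case of Theorem~\ref{thm:ideals} can also be found.

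Condition \eqref{eq:intro} is necessary for the stability of every ergodic homogeneous flow on $M$ (Theorem~\ref{thm:nec}). Without some hypothesis on $X$ it is not sufficient (Example~\ref{exa:twist}), and we do not classify the stable flows outside the scope of Theorem~\ref{thm:suf}.

\section{Preliminaries}\label{sec:prelim}

We keep the notation of the Introduction. Taking $G$ simply connected is no restriction, since one may pass to the universal cover. It ensures that the connected subgroup associated with an ideal of $\g$ is closed and simply connected, with simply connected quotient. We denote that subgroup by the corresponding capital letter. We fix a Euclidean norm on $\g$.

The manifold $M$ carries a $G$-invariant probability measure, and $\|\cdot\|$ is the norm of $L^2(M)$. We put $T(g)v(x)=v(g^{-1}x)$ and let $Y\in\g$ act by $Yv=\frac{d}{dt}T(\exp tY)v|_{t=0}$. Up to sign, this is the generator of the flow of $Y$. The action extends to the enveloping algebra $\UU$ of $\g\otimes\C$. We write $\UU^k$ for the elements of degree at most $k$, and $\|v\|_k=\sum\|Dv\|$, where $D$ runs over a basis of $\UU^k$. These are the Sobolev norms of $M$. Constants $C$ never depend on the function being estimated.

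Each $Y\in\g$ is skew-symmetric, so $\|Yw\|^2\leq\|w\|\,\|Y^2w\|$. Thus the sequence $\|Y^jw\|$ is logarithmically convex, and
\begin{align}\label{eq:convex}
\|Yw\|\leq\|w\|^{1-1/n}\|Y^nw\|^{1/n},\quad w\in\cinfty(M),\ n\geq1.
\end{align}

\subsection{Control between systems of vector fields}

For a subspace $\gr v\subset\g$ with basis $Z_1,\ldots,Z_p$ we put $\|\gr vv\|_k=\sum_i\|Z_iv\|_k$, and likewise for the supremum norm $\|\cdot\|_\infty$. If $\h$ is an ideal then
\begin{align}\label{eq:ideal}
\UU^k\h=\h\,\UU^k,\quad k\geq0.
\end{align}

\begin{Def}
Let $\gr v,\gr w\subset\g$ be subspaces. We say that $\gr v$ \emph{controls} $\gr w$ if for every $k$ there exist $r$ and $C$ such that
\begin{align*}
\|\gr wv\|_k\leq C\|\gr vv\|_r,\quad\forall v\in\cinfty(M).
\end{align*}
The control is \emph{tame} if one can take $r=k+r_0$ with $r_0$ independent of $k$. We write $X$ in place of $\R X$.
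\end{Def}

Both relations are transitive, and are preserved by taking sums of the controlled subspaces.

\begin{Lem}\label{lem:stable}
An ergodic flow generated by $X\in\g$ is stable if and only if $X$ controls $\g$.
\end{Lem}
\begin{proof}
By ergodicity $X$ is injective on the Fr\'echet space $\cinfty(M)/\C$. By the Poincar\'e inequality the topology of this space is given by the norms $\|\g v\|_k$. The Open Mapping Theorem shows that the range of $X$ is closed exactly when the inverse of $X$ is continuous on it.
\end{proof}

\begin{Lem}\label{lem:dense}
If $\h$ is an ideal and $H\Gamma$ is not dense in $G$, then $\h$ annihilates a nonconstant smooth function on $M$.
\end{Lem}
\begin{proof}
The closure $S$ of $H\Gamma$ is a proper closed subgroup, so $G/S$ has positive dimension. The normal subgroup $H$ acts trivially on it. Pull back a nonconstant function by $M\to G/S$.
\end{proof}

\subsection{The Auslander ideal}

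Let $X\in\g$. For $a\in\R$ let $\g_a\subset\g$ and $\UU_a\subset\UU$ be the spectral subspaces of $\ad X$ corresponding to the eigenvalues with real part $a$. Then $\UU^k=\bigoplus_a(\UU^k\cap\UU_a)$ and $\UU_a\UU_b\subset\UU_{a+b}$. We denote by $\gr a_X$ the subalgebra generated by the spaces $\g_a$ with $a\neq0$. It is normalized by $\g_0$, hence is an ideal. It is contained in $[\g,\g]$, because $\g_a=[X,\g_a]$ for $a\neq0$.

The flow of $X$ has the Kolmogorov property if and only if $A_X\Gamma$ is dense in $G$~\cite{dani76}. We shall work with the latter condition.

\section{Smoothing operators adapted to ideals}\label{sec:smoothing}

The purpose of this section is to turn estimates with an error term into linear ones.

\begin{Lem}\label{lem:smoothing}
For each integer $N$ there are linear maps $S_\delta:\D'(M)\to\cinfty(M)$, $0<\delta\leq1$, with the following properties. As $\delta\to0$, $S_\delta u\to u$ in $\D'(M)$, and in $\cinfty(M)$ if $u$ is smooth. If $\h$ is an ideal and $Zu$ is smooth for all $Z\in\h$, then
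\begin{align}
\|\h S_\delta u\|_l&\leq C\delta^{i-l}\|\h u\|_i,\quad 0\leq i\leq l,\label{eq:S1}\\
\|\h(u-S_\delta u)\|_l&\leq C\delta^{i-l}\|\h u\|_i,\quad 0\leq l\leq i\leq N.\label{eq:S2}
\end{align}
\end{Lem}
\begin{proof}
Take $\phi\in\cinfty_c(\g)$ with integral one and vanishing moments of orders $1,\ldots,N$, supported in a ball on which $\exp$ is a diffeomorphism. For $m\in\cinfty(\g)$ let
\begin{align*}
S^m_\delta w=\int_{\g}\phi(Y)\,m(\delta Y)\,T(\exp\delta Y)w\,dY,
\end{align*}
and put $S_\delta=S^1_\delta$. The statements on convergence are clear.

The operator $S_\delta^m$ is convolution with a function on $G$, supported in a fixed compact set, whose derivatives of order $n$ have $L^1$ norm $O(\delta^{-n})$. Placing $l-i$ derivatives on this kernel gives $\|S^m_\delta w\|_l\leq C\delta^{i-l}\|w\|_i$ for $i\leq l$. For $l\leq i\leq N$, Taylor's formula for $Y\mapsto m(Y)T(\exp Y)w$ and the vanishing of the moments give $\|S^m_\delta w-m(0)w\|_l\leq C\delta^{i-l}\|w\|_i$.

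Finally, $ZT(g)=T(g)(\Ad(g^{-1})Z)$. So for a basis $(Z_j)$ of $\h$ we have $Z_jS_\delta u=\sum_{j'}S_\delta^{m_{jj'}}Z_{j'}u$, where the smooth matrix $(m_{jj'})$ is the identity at $0$. Both inequalities follow.
\end{proof}

\begin{Prop}\label{prop:absorb}
Let $\h,\gr l$ be ideals. Suppose that there are positive integers $s,\rho$ such that
\begin{align}\label{eq:holder}
\|\gr lv\|_0\leq Ct\|\gr lv\|_s+Ct^{-\rho}\|\h v\|_s,\quad\forall v\in\cinfty(M),\ 0<t\leq1.
\end{align}
Then $\h$ controls $\gr l$ tamely.
\end{Prop}
\begin{proof}
Let $r=(\rho+1)(s+1)$ and apply Lemma~\ref{lem:smoothing} with $N=r$. Write $v=\sum_{j\geq0}v_j$, where $v_0=S_1v$ and $v_j=(S_{2^{-j}}-S_{2^{1-j}})v$ for $j\geq1$. Then
\begin{align*}
\|\gr lv_j\|_s\leq C2^{js}\|\gr lv\|_0,\qquad\|\h v_j\|_s\leq C2^{j(s-r)}\|\h v\|_r.
\end{align*}
For $0<\eta\leq1$, inequality \eqref{eq:holder} applied to $v_j$ with $t=\eta2^{-j(s+1)}$ gives
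\begin{align*}
\|\gr lv_j\|_0\leq C2^{-j}\left(\eta\|\gr lv\|_0+\eta^{-\rho}\|\h v\|_r\right).
\end{align*}
We sum over $j$ and fix $\eta$ small enough to absorb the first term. This yields $\|\gr lv\|_0\leq C\|\h v\|_r$. Applying it to $Dv$ for $D\in\UU^k$, and using \eqref{eq:ideal} for both ideals, we obtain $\|\gr lv\|_k\leq C\|\h v\|_{k+r}$.
\end{proof}

\section{A Diophantine condition on characters}\label{sec:results}

For a subspace $\gr v\subset\g$ and a character $\xi$ we define
\begin{align*}
d_{\gr v}(\xi)=\bigl|\xi|_{\gr v}\bigr|+\max_{\gamma\in\Sigma}\dist(\xi(\gamma),\Z).
\end{align*}

\begin{Def}
The subspace $\gr v$ is \emph{Diophantine} if there exist $c,\tau>0$ such that $d_{\gr v}(\xi)\geq c|\xi|^{-\tau}$ for every character with $|\xi|\geq1$.
\end{Def}

Since $\gamma\mapsto\dist(\xi(\gamma),\Z)$ is subadditive, the notion does not depend on $\Sigma$. Since characters vanish on $[\g,\g]$, it depends on $\gr v$ only through $\gr v+[\g,\g]$. For $\gr v=\R X$ it is \eqref{eq:intro}.

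\subsection{Main Results}

We begin with the necessary condition, which is proved in Section~\ref{sec:nec} independently of the other results.

\begin{Thm}\label{thm:nec}
Every subspace that controls $\g$ is Diophantine. In particular, the generator of a stable ergodic homogeneous flow on $M$ is Diophantine.
\end{Thm}

For ideals there is a converse. A subspace $\h\subset\g$ is \emph{globally hypoelliptic} if every $u\in\D'(M)$ such that $Zu\in\cinfty(M)$ for all $Z\in\h$ is smooth.

\begin{Thm}\label{thm:ideals}
For an ideal $\h\subset\g$ the following are equivalent:
\begin{enumerate}
\item $\h$ controls $\g$;
\item $\h$ is globally hypoelliptic;
\item $H\Gamma$ is dense in $G$ and $\h$ is Diophantine.
\end{enumerate}
When they hold, the control is tame.
\end{Thm}

For a single vector field our sufficiency result reads as follows.

\begin{Thm}\label{thm:suf}
Let $X\in\g$ be Diophantine and generate an ergodic flow, and let $\bar X$ be its class in $\g/\gr a_X$. Assume one of the following:
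\begin{enumerate}
\item[(K)] $A_X\Gamma$ is dense in $G$;
\item[(C)] $\bar X$ is central;
\item[(L)] $\ad\bar X$ is nilpotent and $\bar X$ belongs to a semisimple subalgebra of $\g/\gr a_X$.
\end{enumerate}
Then the flow is stable. In cases \textup{(K)} and \textup{(C)} there is moreover $r_0$ such that
\begin{align*}
\Bigl\|v-\int_Mv\Bigr\|_k\leq C_k\|Xv\|_{k+r_0},\quad\forall v\in\cinfty(M),\ k\geq0.
\end{align*}
\end{Thm}

Theorem~\ref{thm:intro} follows from Theorems~\ref{thm:nec} and~\ref{thm:suf}. Indeed, (a) is (K). Under (b) we have $[X,\g]\subset\gr a_X$, which is (C). Under (c) the eigenvalues of $\ad\bar X$ are real and have zero real part, so (L) holds.

\section{Consequences of the commutation relations}\label{sec:algebra}

Nothing in this section depends on $\Gamma$. The statements and proofs are valid for the smooth vectors of any unitary representation of $G$.

We first treat the hyperbolic directions. Obtaining derivatives along the stable and unstable directions and then taking brackets is a familiar step in the work of Katok and Spatzier~\cite{ks}.

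\begin{Prop}\label{prop:hyp}
Every $X\in\g$ controls $\gr a_X$ tamely.
\end{Prop}
\begin{proof}
Let $\CC_r$ be the space of those $D\in\UU$ that satisfy an inequality $\|Dv\|\leq C\|Xv\|_r$. Let $D\in\UU^k$ be a generalized eigenvector of $\ad X$ whose eigenvalue $\mu$ has nonzero real part, and put $D_1=[X,D]-\mu D$. Since $X$ is skew-symmetric,
\begin{align*}
|\operatorname{Re}\mu|\,\|Dv\|\leq\|(X-\mu)Dv\|\leq\|DXv\|+\|D_1v\|.
\end{align*}
Induction along the Jordan chain gives $\UU^k\cap\UU_a\subset\CC_k$ for $a\neq0$.

Now let $Y\in\g_a$ with $a\neq0$, and $D\in\UU^k\cap\UU_b$. If $a+b\neq0$ then $YD\in\CC_{k+1}$. If $a+b=0$ then $D\in\UU_{-a}$ and $Y^2D\in\UU_a$ both belong to $\CC_{k+2}$, and so does $YD$ by \eqref{eq:convex}. Hence $Y\UU^k\subset\CC_{k+2}$.

The ideal $\gr a_X$ is spanned by finitely many iterated brackets of such elements $Y$, and each bracket is a combination of products beginning with one of them. Therefore $\gr a_X\UU^k\subset\CC_{k+r_0}$ for a fixed $r_0$. We conclude by \eqref{eq:ideal}.
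\end{proof}

We turn to the nilpotent directions. Let $U,V,W\in\g$ satisfy
\begin{align}\label{eq:triple}
[W,U]=2U,\quad[W,V]=-2V,\quad[U,V]=W.
\end{align}
Let $\gr s$ be their span, $\UU(\gr s)\subset\UU$ its enveloping algebra and $\JJ=\gr s\,\UU(\gr s)$. In the presence of a spectral gap, the first part of the next lemma is contained in the estimates of~\cite{ff03}. We need it without a gap.

\begin{Lem}\label{lem:sl2}
For every $A\in\JJ$ there exist $B_1,\ldots,B_p\in\UU(\gr s)$ such that
\begin{align}\label{eq:sl2a}
\|Aw\|\leq\sum_{i=1}^p\|B_iUw\|,\quad\forall w\in\cinfty(M).
\end{align}
Moreover,
\begin{align}\label{eq:sl2b}
\|Uw\|^2\leq\|VUw\|\,\|U^2w\|,\quad\forall w\in\cinfty(M).
\end{align}
\end{Lem}
\begin{proof}
Let $\mathcal K$ be the space of those $A\in\UU(\gr s)$ that satisfy an inequality \eqref{eq:sl2a}. It contains $\UU(\gr s)U$. By the Poincar\'e--Birkhoff--Witt Theorem it is enough to show that $W^iV^j\in\mathcal K$ whenever $(i,j)\neq(0,0)$.

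The Casimir element
\begin{align*}
\Omega=W^2+2UV+2VU=W^2+2W+4VU
\end{align*}
is symmetric and commutes with $\gr s$. Put $\omega_j=4j(j+1)$ and $R_j=\Omega-W^2-\omega_j$. Multiply $\Omega-W^2-2W=4VU$ on the left by $W^iV^j$. Since $V^jW=(W+2j)V^j$, we get
\begin{align*}
\bigl(R_j-(4j+2)W\bigr)W^iV^j=4W^iV^{j+1}U.
\end{align*}
As $R_j$ is symmetric and commutes with the skew-symmetric operator $W$, it follows that
\begin{align}\label{eq:energy}
\|R_jW^iV^jw\|^2+(4j+2)^2\|W^{i+1}V^jw\|^2=16\|W^iV^{j+1}Uw\|^2.
\end{align}
Thus $W^{i+1}V^j\in\mathcal K$ and $(\Omega-\omega_j)V^j=R_jV^j+W^2V^j\in\mathcal K$ for all $i,j\geq0$.

It remains to treat $V^j$ for $j\geq1$. Write $e_n=(\Omega-\omega_n)V^nw$ and $z=V^jw$. Moving one factor $V$ across the inner product gives
\begin{align*}
\langle e_{j-1},e_{j+1}\rangle=-\langle(\Omega-\omega_{j-1})z,(\Omega-\omega_{j+1})z\rangle=-\langle e_j+8jz,\ e_j-8(j+1)z\rangle.
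\end{align*}
Hence
\begin{align*}
64j(j+1)\|z\|^2\leq\|e_{j-1}\|\,\|e_{j+1}\|+\|e_j\|^2+8(2j+1)\|e_j\|\,\|z\|.
\end{align*}
So $\|z\|\leq C(\|e_{j-1}\|+\|e_j\|+\|e_{j+1}\|)$, and $V^j\in\mathcal K$.

For \eqref{eq:sl2b}, note that
\begin{align*}
2\|Uw\|^2=\operatorname{Re}\langle(WU-UW)w,Uw\rangle=\operatorname{Re}\langle Ww,U^2w\rangle,
\end{align*}
while \eqref{eq:energy} with $i=j=0$ gives $\|Ww\|\leq2\|VUw\|$.
\end{proof}

Inequality \eqref{eq:sl2b} says that a vector in the range of $U$ is never almost invariant under $\gr s$. It takes the place of the spectral gap in the following induction.

\begin{Prop}\label{prop:unip}
If \eqref{eq:triple} holds then $U$ controls the ideal $\gr a_W$, which contains $U$.
\end{Prop}
\begin{proof}
Let $\CC$ be the space of those $D\in\UU$ that satisfy $\|Dv\|\leq C\|Uv\|_r$ for some $C$ and $r$. It contains $\UU U$. Each $\UU^k$ is a finite dimensional $\gr s$-module, so $\ad U$ is nilpotent on it. We claim that
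\begin{align}\label{eq:claim}
\UU(\gr s)UD\subset\CC\quad\text{and}\quad\JJ D\subset\CC,\quad\forall D\in\UU.
\end{align}
For a given $D$, the first inclusion implies the second, by \eqref{eq:sl2a} with $w=Dv$. We prove the first by induction on the least $n$ such that $(\ad U)^nD=0$, the case $n=0$ being trivial. Let $D_1=[U,D]$. By induction $\JJ D_1\subset\CC$. Since $UD=DU+D_1$, we have $\JJ UD\subset\CC$. In particular $VUD$ and $U^2D$ belong to $\CC$, so \eqref{eq:sl2b} with $w=Dv$ gives $UD\in\CC$. As $\UU(\gr s)=\C+\JJ$, the claim is proved.

By \emph{weights} we mean eigenvalues of $\ad W$. Every vector of positive weight in $\UU$ has the form $[U,D]$, hence belongs to $\CC$ by \eqref{eq:claim}. Let $Z\in\g$ have positive weight and let $D\in\CC$. For large $n$, $Z^nD$ is a sum of vectors of positive weight, so $Z^nD\in\CC$. By \eqref{eq:convex}, $ZD\in\CC$.

Thus the subalgebra $\{Y\in\g:Y\CC\subset\CC\}$ contains all vectors of positive weight. By \eqref{eq:claim} it also contains $\gr s$. It therefore contains every nontrivial irreducible $\gr s$-submodule of $\g$, and so every $Y\in\g$ of weight $m\neq0$. For such $Y$ and any $D\in\UU$, \eqref{eq:claim} now gives
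\begin{align*}
mYD=W(YD)-Y(WD)\in\CC+Y\CC\subset\CC.
\end{align*}
Finally, $\{Y\in\g:Y\UU\subset\CC\}$ is a subalgebra, and we have shown that it contains the generators of $\gr a_W$. We conclude by \eqref{eq:ideal}.
\end{proof}

\section{Interlude: global hypoellipticity of ideals}\label{sec:ideals}

Until the proof of Theorem~\ref{thm:ideals}, $\h$ is an ideal such that the group $\Lambda=H\Gamma$ is dense in $G$. We measure how long a path in an $H$-orbit must be in order to come close to a prescribed point.

For a connected normal subgroup $L$, let $|q|_L$ be the distance from the identity to $q$ in the left-invariant metric of $L$ given by the norm of $\g$. This function is symmetric and subadditive, and
\begin{align}\label{eq:length}
|gqg^{-1}|_L\leq\|\Ad g\|\,|q|_L,\qquad|v(qx)-v(x)|\leq C|q|_L\|\gr lv\|_\infty.
\end{align}
Since $L$ is closed, $|q|_L$ and $|q|_G$ are comparable when $q\in L$ stays in a compact subset of $G$.

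For $\lambda\in\Lambda$ let $\cost(\lambda)=\inf\{|h|_H:h\in H,\ \lambda\in h\Gamma\}$. If $\lambda=h\gamma$ and $\lambda'=h'\gamma'$, then $\lambda\lambda'=(\lambda h'\lambda^{-1})h\gamma\gamma'$ and $\lambda^{-1}=(\lambda^{-1}h^{-1}\lambda)\gamma^{-1}$. Hence
\begin{align}\label{eq:cost}
\cost(\lambda\lambda')\leq\cost(\lambda)+\|\Ad\lambda\|\cost(\lambda'),\qquad\cost(\lambda^{-1})\leq\|\Ad\lambda^{-1}\|\cost(\lambda).
\end{align}

Let $L\supset H$ be a connected normal subgroup in which $\Lambda\cap L$ is dense. An \emph{$\epsilon$-approximation} of $q\in L$ is an element $\lambda\in\Lambda\cap L$ with $|\lambda^{-1}q|_L\leq\epsilon$. For $0<\epsilon\leq1$ put
\begin{align*}
c_L(\epsilon)=1+\sup_{|q|_L\leq1}\ \inf\{\cost(\lambda):\lambda\text{ is an $\epsilon$-approximation of }q\}.
\end{align*}
This is finite by compactness, and nonincreasing in $\epsilon$. A compact subset of $L$ is covered by finitely many left translates of the unit ball by elements of $\Lambda\cap L$. By \eqref{eq:cost}, its points have $\epsilon$-approximations of cost $O(c_L(\epsilon))$.

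The next lemma is the commutator step of the Solovay--Kitaev algorithm~\cite{kitaev,kuperberg}, with cost in place of word length. For the use of such quantitative density in cohomological and mixing problems on compact groups see~\cite{dolgopyat02,dolgopyat05}.

\begin{Lem}\label{lem:SK}
Let $L$ be as above and $K=H[L,L]$. Then $\Lambda\cap K$ is dense in $K$, and for all small $\epsilon$
\begin{align*}
c_K(C\epsilon^{3/2})\leq c_K(\epsilon)+Cc_L(\epsilon).
\end{align*}
\end{Lem}
\begin{proof}
The closure of $\Lambda\cap K$ contains $H$ and all commutators of elements of $L$, so it is $K$. Choose $A_i,B_i\in\gr l$ such that the brackets $[A_i,B_i]$ form a basis of a complement of $\h$ in $\gr k$.

Let $|q|_K\leq1$, and let $\lambda$ be an $\epsilon$-approximation of $q$ in $K$ of cost at most $c_K(\epsilon)$. Then
\begin{align*}
\lambda^{-1}q=\exp\Bigl(Z+\sum_it_i[A_i,B_i]\Bigr),\quad Z\in\h,\quad|Z|+\sum_i|t_i|=O(\epsilon).
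\end{align*}
Let $a_i$ and $b_i$ be $\epsilon$-approximations in $L$ of $\exp(\operatorname{sgn}(t_i)|t_i|^{1/2}A_i)$ and $\exp(|t_i|^{1/2}B_i)$, of cost at most $c_L(\epsilon)$. By the Baker--Campbell--Hausdorff formula,
\begin{align*}
a_ib_ia_i^{-1}b_i^{-1}=\exp\bigl(t_i[A_i,B_i]+O(\epsilon^{3/2})\bigr).
\end{align*}
So $\lambda'=\exp(Z)\prod_ia_ib_ia_i^{-1}b_i^{-1}$ belongs to $\Lambda\cap K$ and $|(\lambda\lambda')^{-1}q|_K=O(\epsilon^{3/2})$. The number of factors is fixed and all of them lie in a fixed compact set. Hence \eqref{eq:cost} gives $\cost(\lambda\lambda')\leq c_K(\epsilon)+Cc_L(\epsilon)$.
\end{proof}

\begin{Lem}\label{lem:abelian}
Suppose that $\h$ is Diophantine, and let $K=H[G,G]$. There is $\nu>0$ such that for all small $\epsilon$
\begin{align*}
c_G(C\epsilon)\leq C\epsilon^{-\nu}+Cc_K(\epsilon).
\end{align*}
\end{Lem}
\begin{proof}
We may assume $K\neq G$. Let $\pi$ be the projection onto the vector group $G/K$. Since $\pi(\Gamma)$ is dense, we can write $\Sigma=\{\gamma_1,\ldots,\gamma_p\}$ and identify $G/K$ with $\R^d$ so that $\pi(\gamma_1),\ldots,\pi(\gamma_d)$ is the standard basis. Put $\alpha_j=\pi(\gamma_j)$. For $n\in\Z^d$ the character $n\cdot\pi$ vanishes on $\h$. The hypothesis, together with density for the finitely many small $n$, gives
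\begin{align}\label{eq:dioph}
\max_{j>d}\dist(n\cdot\alpha_j,\Z)\geq c|n|^{-\tau},\quad n\in\Z^d\setminus0.
\end{align}

Let $|q|_G\leq1$. We first approximate $\pi(q)$. Take a nonnegative bump function $\psi$ on $\R^d/\Z^d$, with integral one, supported in the $\epsilon$-ball around $\pi(q)$, and obtained by rescaling a fixed one. Then $\sum_n|n|^\tau|\hat\psi(n)|\leq C\epsilon^{-\nu}$ with $\nu=\tau+d$. By \eqref{eq:dioph} and the bound for geometric sums, the mean of $\psi(\sum_{j>d}m_j\alpha_j)$ over $0\leq m_j<N$ is at least $1-C\epsilon^{-\nu}/N$. This is positive for some $N=O(\epsilon^{-\nu})$. So there is $m\in\Z^p$ with
\begin{align*}
|m|=O(\epsilon^{-\nu}),\qquad\Bigl|\pi(q)-\sum_{j=1}^pm_j\alpha_j\Bigr|\leq\epsilon.
\end{align*}
Join $0$ to $m$ by a lattice path with $O(|m|)$ steps that stays at bounded distance from the straight segment. The path defines a word in $\Sigma\cup\Sigma^{-1}$. All partial products of this word project into a closed ball $B\subset\R^d$, centered at $0$ and independent of $q$ and $\epsilon$.

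Next we modify the word so that its partial products are bounded in $G$. Let $\sigma$ be a smooth section of $\pi$ sending $0$ to the identity, and let $E=\sigma(B)\{k\in K:|k|_K\leq1\}$. Suppose that $\lambda\in E$, $\gamma\in\Sigma\cup\Sigma^{-1}$ and $\pi(\lambda\gamma)\in B$. Then $\lambda\gamma=\sigma(\pi(\lambda\gamma))k$ with $k$ in a fixed compact subset of $K$. By density there is $\kappa$ in a fixed finite subset of $\Lambda\cap K$ with $|k\kappa|_K\leq1$. Thus $\lambda\gamma\kappa\in E$.

We insert such a correction after each letter. The projections do not change, and by \eqref{eq:cost} each step adds $O(1)$ to the cost. We obtain $\lambda\in\Lambda\cap E$ with $\cost(\lambda)=O(\epsilon^{-\nu})$ and $|\pi(\lambda^{-1}q)|\leq\epsilon$.

Finally, $\lambda^{-1}q=k\,\sigma(\pi(\lambda^{-1}q))$ with $k$ in a fixed compact subset of $K$. Let $\lambda'$ be an $\epsilon$-approximation of $k$ in $K$ of cost $O(c_K(\epsilon))$. Then $\lambda\lambda'$ is a $C\epsilon$-approximation of $q$ with the required cost.
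\end{proof}

\begin{Prop}\label{prop:poincare}
Let $\h$ be an ideal with $H\Gamma$ dense in $G$. Then $\h$ controls $\gr l$ tamely in each of the following cases:
\begin{enumerate}
\item[(i)] $\gr l=\g$ and $\h$ is Diophantine;
\item[(ii)] $\gr l=[\g,\g]$ is perfect and contains $\h$.
\end{enumerate}
\end{Prop}
\begin{proof}
In both cases $\Lambda\cap L$ is dense in $L$; in case (ii) this is because it contains $[\Lambda,\Lambda]$. Put $K=H[L,L]$. For some $C\geq1$ and all small $\epsilon$,
\begin{align}\label{eq:LK}
c_L(C\epsilon)\leq C\epsilon^{-\nu}+Cc_K(\epsilon).
\end{align}
In case (i) this is Lemma~\ref{lem:abelian}, and in case (ii) it is trivial since $K=L$. Combine it with Lemma~\ref{lem:SK} applied at $C\epsilon$. As $\epsilon^{3/2}=o(\epsilon)$, for small $\epsilon$ we get
\begin{align*}
c_K(\epsilon/2)\leq C'\bigl(c_K(\epsilon)+\epsilon^{-\nu}\bigr).
\end{align*}
By iteration, $c_K(\epsilon)$ is bounded by a power of $1/\epsilon$. By \eqref{eq:LK} there is then an integer $b$ with $c_L(\epsilon)\leq C\epsilon^{-b}$ for $0<\epsilon\leq1$.

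Let $Z\in\gr l$ be a unit vector, $0<t\leq1$, and $x=g\Gamma$ with $g$ in a fixed compact set. The element $q=g^{-1}\exp(tZ)g$ lies in a fixed compact subset of $L$. So $q=\lambda e$, where $|e|_L\leq\epsilon$, $\lambda\in h\Gamma$ and $|h|_H\leq C\epsilon^{-b}$. Here $\lambda$ is bounded, and
\begin{align*}
\exp(tZ)x=(g\lambda e\lambda^{-1}g^{-1})(ghg^{-1})x.
\end{align*}
By \eqref{eq:length} and Taylor's formula,
\begin{align*}
t|Zv(x)|\leq C\epsilon\|\gr lv\|_\infty+C\epsilon^{-b}\|\h v\|_\infty+t^2\|Z^2v\|_\infty.
\end{align*}
Take $\epsilon=t^2$. The Sobolev embedding gives \eqref{eq:holder} with $s=\dim G+1$ and $\rho=2b+1$, and Proposition~\ref{prop:absorb} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ideals}]
By Proposition~\ref{prop:poincare}, (3) implies (1), with tame control. By Lemma~\ref{lem:dense} and Theorem~\ref{thm:nec}, (1) implies (3).

Assume (1), and let $u$ be a distribution such that $Zu$ is smooth for all $Z\in\h$. By \eqref{eq:S1} with $i=l$, every norm $\|\h S_\delta u\|_r$ is bounded as $\delta\to0$. Hence so is every norm $\|\g S_\delta u\|_k$, and $u$ is smooth.

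Assume (2). The kernel of $\h$ consists of smooth functions. These are constant: for a nonconstant real $u$ in the kernel, the indicator function of a suitable set $\{u>a\}$ would be a nonsmooth element of the kernel. By (2), $\cinfty(M)$ is complete for the norms $\|v\|+\|\h v\|_r$. The Open Mapping Theorem gives, for each $k\geq1$, an inequality $\|v\|_k\leq C(\|v\|+\|\h v\|_r)$. For $v$ of mean zero the term $\|v\|$ can be dropped, since otherwise Rellich's Theorem would produce a nonzero element of the kernel with mean zero. This proves (1).
\end{proof}

\section{Sufficiency of the Diophantine condition}\label{sec:suf}

In case (K) of Theorem~\ref{thm:suf} the subspace $\R X+\gr a_X$ need not be an ideal, and $\gr a_X$ need not be Diophantine. The following structural fact removes this difficulty.

\begin{Lem}\label{lem:perfect}
If $A_X\Gamma$ is dense in $G$ then $[\g,\g]$ is perfect.
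\end{Lem}
\begin{proof}
Let $\theta$ be a finite dimensional real representation of $G$. The Borel Density Theorem, in the form given in~\cite{dani80}, says that the Zariski closure of $\theta(\Gamma)$ contains $\theta(\exp\R Y)$ whenever $d\theta(Y)$ is nilpotent. This applies to $Y\in\g_a$ with $a\neq0$, since $d\theta(Y)$ shifts by $a$ the real parts of the eigenvalues of $d\theta(X)$. So the Zariski closure contains $\theta(A_X\Gamma)$, and by density
\begin{align}\label{eq:zariski}
\text{$\theta(\Gamma)$ and $\theta(G)$ have the same Zariski closure.}
\end{align}

Let $R$ be the radical of $G$ and $N$ its nilradical. By Auslander's Theorem~\cite[Theorem~8.24]{raghunathan}, the closure of the image of $\Gamma$ in $G/R$ has solvable identity component. Its Lie algebra is invariant under $\Ad\Gamma$, so by \eqref{eq:zariski} it is a solvable ideal of $\g/\gr r$, hence zero. Thus $R\Gamma$ is closed and $\Gamma\cap R$ is cocompact in $R$. By Mostow's Theorem~\cite[Theorem~3.3]{raghunathan}, $\Gamma\cap N$ is cocompact in $N$. The $\Z$-span of $\log(\Gamma\cap N)$ is then a lattice in $\gr n$~\cite[Theorem~2.12]{raghunathan}, and it is preserved by $\Ad\Gamma$.

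From now on $\theta$ is the adjoint representation on $\gr n$, so that $\theta(\Gamma)\subset\mathrm{GL}_n(\Z)$ in a suitable basis. The Zariski closure $\mathbf G$ of $\theta(\Gamma)$ is defined over $\Q$. By \eqref{eq:zariski} it is connected and contains $\theta(G)$. Let $\chi$ be the composition of $\theta$ with the $\Q$-morphism $\mathbf G\to\mathbf G/[\mathbf G,\mathbf G]$. A $\Q$-morphism of linear groups maps a finite index subgroup of the integer points to integer points, so $\chi(\Gamma)$ is discrete. Also $\chi$ is trivial on $A_X\subset[G,G]$. By density $\chi(G)=\chi(\Gamma)$, which is trivial because $G$ is connected.

Hence $\theta(G)\subset[\mathbf G,\mathbf G]$. The Lie algebra of $[\mathbf G,\mathbf G]$ is the complexification of $[d\theta(\g),d\theta(\g)]$, by~\cite[7.8 and 7.9]{borel}. So $d\theta(\g)$ is perfect.

It follows that $\g=\gr p+\gr c$, where $\gr p$ is the last term of the derived series of $\g$ and $\gr c=\ker d\theta$. The solvable algebra $\g/\gr p$ is a quotient of $\gr c$, hence of its radical $\gr c\cap\gr r$. The derived algebra of $\gr c\cap\gr r$ lies in $\gr n$, so it is central in $\gr c\cap\gr r$. Thus $\gr c\cap\gr r$ is a nilpotent ideal. It is therefore contained in $\gr n$, and it is abelian since it centralizes $\gr n$. We conclude that $\g/\gr p$ is abelian, that is, $[\g,\g]=\gr p$.
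\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suf}]
In each case we find an ideal $\h$ that contains $X$ and is controlled by $X$. By Proposition~\ref{prop:hyp}, $X$ controls $\gr a_X$ tamely.

In case (K), Lemma~\ref{lem:perfect} and Proposition~\ref{prop:poincare}(ii) show that $\gr a_X$ controls $[\g,\g]$ tamely. We take $\h=\R X+[\g,\g]$.

In case (C) we take $\h=\R X+\gr a_X$.

In case (L) we may assume $\bar X\neq0$. By the Jacobson--Morozov Theorem there is a triple $\bar U,\bar V,\bar W$ in $\g/\gr a_X$ that satisfies \eqref{eq:triple}, with $\bar U=\bar X$. By Levi's Theorem a surjection onto a semisimple Lie algebra splits, so the triple lifts to a triple $U,V,W$ in $\g$. Since $X-U\in\gr a_X$, $X$ controls $U$. By Proposition~\ref{prop:unip} it controls $\h=\gr a_X+\gr a_W$, which contains $X$.

Because $X\in\h$, the ideal $\h$ is Diophantine, and $H\Gamma$ is dense by ergodicity and Lemma~\ref{lem:dense}. By Theorem~\ref{thm:ideals}, $\h$ controls $\g$ tamely. So $X$ controls $\g$, and the flow is stable by Lemma~\ref{lem:stable}. In cases (K) and (C) every control used was tame, which gives the stated estimate.
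\end{proof}

\section{A family of almost invariant functions}\label{sec:nec}

We now prove Theorem~\ref{thm:nec}, by correcting a character that is almost integral on $\Gamma$ so that its exponential descends to $M$.

\begin{Lem}\label{lem:primitive}
There is a linear map $\beta\mapsto b_\beta$ from $\Hom(\Gamma,\R)$ to $\cinfty(G;\R)$ such that $b_\beta(g\gamma)=b_\beta(g)+\beta(\gamma)$. For $Y\in\g$ the function $Yb_\beta$ descends to $M$, and each of its $\mathscr C^k$ norms is $O(|\beta|)$.
\end{Lem}
\begin{proof}
Choose a real $\zeta\in\cinfty_c(G)$ with $\sum_{\gamma\in\Gamma}\zeta(g\gamma)=1$, and put $b_\beta(g)=-\sum_\gamma\zeta(g\gamma)\beta(\gamma)$. The identity follows by reindexing the sum. The operator $Y$ commutes with right translations, so $Yb_\beta$ is $\Gamma$-invariant. The bounds hold because $\Hom(\Gamma,\R)$ is finite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
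If $\gr v$ is not Diophantine, there are characters $\xi_n$ with $|\xi_n|\geq1$ and $d_n:=d_{\gr v}(\xi_n)\leq n^{-1}|\xi_n|^{-n}$. Fix elements of $\Gamma$ that project to a basis of its abelianization modulo torsion. Rounding the values of $\xi_n$ on them to the nearest integers defines $\eta_n\in\Hom(\Gamma,\Z)$. The difference $\beta_n=\xi_n|_\Gamma-\eta_n$ satisfies $|\beta_n|=O(d_n)$.

The function $v_n=\exp\bigl(2\pi i(\xi_n-b_{\beta_n})\bigr)$ is right $\Gamma$-invariant, has modulus one, and satisfies
\begin{align*}
Yv_n=-2\pi i\bigl(\xi_n(Y)+Yb_{\beta_n}\bigr)v_n,\quad Y\in\g.
\end{align*}
Hence $\|\gr vv_n\|_r\leq C_rd_n|\xi_n|^r\to0$ for every $r$, whereas $\|\g v_n\|_0\geq c|\xi_n|-Cd_n$ does not tend to zero. So $\gr v$ does not control $\g$. The statement about flows follows from Lemma~\ref{lem:stable}.
\end{proof}

\section{Remarks and examples}\label{sec:examples}

We first give an example with both a compact factor and a radical, and then compare our criterion with Katok's.

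\begin{Exa}
Let $n\geq2$ and $q=x_1^2+\cdots+x_n^2-\sqrt2\,x_{n+1}^2$. The two real embeddings of $\Q(\sqrt2)$ realize a finite index subgroup of $\mathrm{SO}(q,\Z[\sqrt2])\ltimes\Z[\sqrt2]^{n+1}$ as a cocompact lattice in
\begin{align*}
\bigl(\mathrm{SO}(n,1)^0\ltimes\R^{n+1}\bigr)\times\bigl(\mathrm{SO}(n+1)\ltimes\R^{n+1}\bigr).
\end{align*}
The lattice projects densely to the second factor. Let $X\in\gr{so}(n,1)$ be nonzero, with real spectrum. Its flow is ergodic by the Mautner phenomenon~\cite{moore}. It is either unipotent, or partially hyperbolic without being accessible. The Lie algebra is perfect, so the flow is stable by Theorem~\ref{thm:intro}.
\end{Exa}

\subsection{Relationship with Katok's conjecture}

\begin{Cor}\label{cor:katok}
Suppose that $[G,G]\Gamma$ is closed, and let $X$ generate an ergodic flow satisfying \textup{(K)}, \textup{(C)} or \textup{(L)}. The flow is unstable if and only if it projects onto a Liouville linear flow on the torus $G/[G,G]\Gamma$.
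\end{Cor}
\begin{proof}
The image of $\Gamma$ in $G/[G,G]$ is a lattice. Let $\Xi$ be the dual lattice in the space of characters. Then $d_X(\xi)$ is comparable to $|\xi(X)|+\dist(\xi,\Xi)$. If $|\xi|\geq1$ and $d_X(\xi)$ is small, the point $n\in\Xi$ nearest to $\xi$ is nonzero, has norm comparable to $|\xi|$, and satisfies $|n(X)|\leq Cd_X(\xi)$. On the other hand, $d_X(n)$ is comparable to $|n(X)|$ for $n\in\Xi$. So $X$ is Diophantine if and only if $|n(X)|\geq c|n|^{-\tau}$ on $\Xi\setminus0$ for some $c,\tau>0$. The linear flow is ergodic, so it is Liouville exactly when this fails. Now apply Theorems~\ref{thm:nec} and~\ref{thm:suf}.
\end{proof}

For the remaining examples let $S$ be the universal cover of $\mathrm{PSL}_2(\R)$, and let $\Gamma_0\subset S$ be the preimage of the fundamental group of a closed orientable hyperbolic surface. Given a homomorphism $\varphi:\Gamma_0\to\R^d$ that factors through the surface group, put
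\begin{align*}
G=S\times\R^d,\qquad\Gamma=\{(\gamma,\varphi(\gamma)+m):\gamma\in\Gamma_0,\ m\in\Z^d\}.
\end{align*}
Then $M$ is a flat torus bundle over $S/\Gamma_0$.

\begin{Exa}\label{exa:flat}
Let $d=1$ and $\varphi(\Gamma_0)\not\subset\Q$. Let $X=(W,a)$, with $W\in\gr{sl}_2(\R)$ hyperbolic and $a\in\R$. Then $A_X=S$ and (K) holds. If $a\neq0$ then \eqref{eq:intro} is automatic and the flow is stable. If $a=0$, it is stable if and only if
\begin{align*}
\max_j\dist(n\varphi(\gamma_j),\Z)\geq cn^{-\tau},\quad n\geq1,
\end{align*}
for some $c,\tau>0$, where the $\gamma_j$ are generators of $\Gamma_0$. Kolmogorov flows have no toral factors, so the closedness of $[G,G]\Gamma$ cannot be omitted from Corollary~\ref{cor:katok}. Small divisors of this type are familiar from compact group extensions of hyperbolic systems~\cite{dolgopyat02,dolgopyat05}.
\end{Exa}

\subsection{The role of the hypotheses}

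The last example shows that Theorem~\ref{thm:suf} does not extend to the sum of an element of type (L) and a central one.

\begin{Exa}\label{exa:twist}
Let $d=2$, and choose $\varphi$ with $\varphi(\gamma_1)=(\sqrt2,\sqrt3)$ for some $\gamma_1\in\Gamma_0$. By Liouville's inequality every $X\in\g$ is Diophantine. Let $U\in\gr{sl}_2(\R)$ be the standard nilpotent element and $X=(U,(1,\alpha))$. We choose the irrational number $\alpha$ so that $\vartheta_n=2\pi(n_1+\alpha n_2)$ satisfies $|\vartheta_n|<\exp(-e^{|n|})$ for infinitely many $n\in\Z^2\setminus0$. The flow is ergodic by the Mautner phenomenon, since $S\Gamma$ is dense.

On functions with frequency $n$ along the fibers, $X$ acts as $U-i\vartheta_n$, and $S$ acts by the representation induced from a unitary character of the surface group. By the Riemann--Roch Theorem the associated flat line bundle has nonzero holomorphic and antiholomorphic $1$-forms. So both discrete series of extreme weight $\pm2$ occur. A unit extreme vector $f$ in one of them has matrix coefficient $(1\mp it/2)^{-2}$ along $\exp(tU)$. Hence its spectral measure for $-iU$ is $4|s|e^{-2|s|}ds$ on a half-line, and the two series give opposite half-lines. We select the one on which $s$ and $\vartheta_n$ have opposite signs.

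Extend $(is-i\vartheta_n)^{-1}$ from that half-line to a smooth function $\psi$ on $\R$ that lies in $L^2$ together with all its derivatives. Put $v=\psi(-iU)f$. The function $v$ is smooth, because $\hat\psi$ is integrable against every polynomial and $\|T(\exp tU)f\|_k$ grows polynomially in $t$. It has mean zero and $Xv=f$. Along our sequence of frequencies,
\begin{align*}
\|v\|^2=\int_0^\infty\frac{4se^{-2s}}{(s+|\vartheta_n|)^2}\,ds\geq c\log\frac1{|\vartheta_n|}\geq ce^{|n|},\qquad\|f\|_r\leq C_r|n|^r.
\end{align*}
By Lemma~\ref{lem:stable} the flow is not stable.
\end{Exa}

\end{document}
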